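# Large solitary and periodic traveling waves for the free boundary Navier–Stokes equations at every speed

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pressure distribution of prescribed shape moves at constant speed over a layer of viscous incompressible fluid with gravity and surface tension. We prove that, for every nonzero speed and every viscosity, suitable multiples of this pressure sustain solitary waves of any prescribed size, in two and three dimensions. We also construct a global continuum of periodic waves. In two dimensions, if the pressure is nowhere locally constant, this continuum contains waves of every maximal slope.

## 1. Introduction and results

Let $d\in\{1,2\}$ and $n=d+1$. Fix a viscosity $\mu>0$, surface tension $\sigma>0$, specific weight $g>0$, depth $b>0$, density $\rho\ge0$ and speed $\gamma\ne0$. None of these is assumed small or large. The case $\rho=0$ is Stokes flow.

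An external pressure $\kappa\phi(x-\gamma te_1)$ acts on the surface, with given profile $\phi$ and amplitude $\kappa\ge0$. In coordinates moving with it, the fluid occupies $\Omega_h=\{(x,y):0<y<h(x)\}$. Write
$$\eta=h-b,\quad v=u-\gamma e_1,\quad N=(-\nabla h,1),\quad Du=\tfrac12(\nabla u+\nabla u^{T}),\quad T=2\mu Du-pI.$$
The curvature is $\mathcal H=\operatorname{div}(\nabla h/|N|)=a(\nabla h):\nabla^2h$, where $a$ is smooth, symmetric and positive definite. Traveling waves solve
$$
\begin{aligned}
&\rho\, v\cdot\nabla u-\operatorname{div}T=0,\qquad \operatorname{div}u=0&&\text{in }\Omega_h,\\
&TN=(\sigma\mathcal H-g\eta-\kappa\phi)N,\qquad v\cdot N=0&&\text{on }y=h(x),\\
&u=0&&\text{on }y=0.
\end{aligned}\tag{1}
$$

A *periodic wave* is a smooth solution over $\mathbb T=\prod_{j\le d}\mathbb R/\ell_j\mathbb Z$ with $h>0$ of mean $b$. A *solitary wave* is a smooth solution over $\mathbb R^d$ with $h>0$, $u\in H^1$ and $\nabla h\in L^2$, such that $\eta,u,p$ and all their derivatives tend to zero as $|x|\to\infty$.

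### Previous results

- Leoni and Tice [LT] constructed small solitary waves for small forcing. Koganemaru and Tice [KT] obtained small periodic waves.
- Banihashemi and Nguyen [BN] constructed large periodic solutions of (1) for sufficiently small speed, by perturbing hydrostatic states. After their Theorem 1.1 they state that the existence of large solitary waves is open, with or without surface tension.
- For gravity-driven flow down an incline, Stevenson and Tice [ST] constructed shallow-water bores, and Abraham and Wheeler [AW] constructed a global curve of two-dimensional periodic roll waves. The alternatives in [AW] include a closed loop and blow-up of the curvature or velocity.
- For Darcy flow, Nguyen [N] obtained large periodic waves at any speed by global continuation. Nguyen and Stevenson [NS] treated two-dimensional Darcy flow without surface tension.

### New results

For $0<\alpha<1$ put
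$$\mathsf S_\alpha(h)=\|\log(h/b)\|_\infty+\|\nabla h\|_\infty+\sup_{0<|x-x'|\le1}\frac{|\nabla h(x)-\nabla h(x')|}{|x-x'|^\alpha}.$$

**Theorem 1 (large solitary waves).** *Let $0\not\equiv\phi\in C_c^\infty(\mathbb R^d)$, and let $s>0$ be arbitrary.*

*(a) If $d=1$, then for some $\kappa>0$ there is a solitary wave with $\|h-b\|_\infty+\|h'\|_\infty=s$.*

*(b) If $d=2$ and $0<\alpha<1$, then for some $\kappa>0$ there is a solitary wave with $\mathsf S_\alpha(h)=s$.*

This answers the question of [BN] in the presence of surface tension, at every nonzero speed.

Topologize periodic waves by convergence of $\kappa$ and $C^\infty$ convergence of $h$ and $(u,p)(x,zh(x))$, $0\le z\le1$. Let $\mathcal C$ be the connected component of the rest state $(\kappa,h,u,p)=(0,b,0,0)$.

**Theorem 2 (large periodic waves).** *Let $\phi\in C^\infty(\mathbb T)$ be nonconstant.*

*(a) Either $\inf_{\mathcal C}\min h=0$, or the gradients $\nabla h$ of the waves in $\mathcal C$ are not equicontinuous. In particular each $\mathsf S_\alpha$ takes every value in $[0,\infty)$ on $\mathcal C$.*

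*(b) If $d=1$, then $\kappa+\|h'\|_\infty$ is unbounded on $\mathcal C$. If moreover $\phi$ is constant on no interval, then $\|h'\|_\infty$ takes every value in $[0,\infty)$ on $\mathcal C$.*

Both theorems rest on an estimate whose hypotheses involve only the shape of the surface. We use it in two settings:

- **(P)** The torus and a nonconstant $\phi\in C^\infty(\mathbb T)$ are fixed.
- **(S)** A nonzero $\phi\in C_c^\infty(\mathbb R^d)$ is fixed and periodized with large periods.

Constants may depend on $\phi$ and the physical parameters. In setting (S) they never depend on the periods. Let $E$ be the integral of $|\nabla u|^2$ over one period of $\Omega_h$.

**Theorem 3 (a priori estimate).** *Consider periodic waves with*
$$0<m\le h\le L,\qquad|\nabla h|\le L.\tag{2}$$
*If $d=2$, assume also that $\nabla h$ has modulus of continuity $\omega$. Then $\kappa$, $E$ and the $C^k$ norms of $h,u,p$ are bounded in terms of $k,m,L$ and, if $d=2$, $\omega$.*

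We do not treat $\sigma=0$ or overhanging surfaces. For $d=2$ we do not determine which term of $\mathsf S_\alpha$ becomes large.

### Method

The key idea is Nguyen's [N]. Viscosity forbids unforced waves, so the branch leaving the rest state cannot close up. We use this rigidity a second time to prevent waves from escaping to infinity as the period grows. Long-period limits are classical for inviscid waves [AT].

The compactness argument of [N] does not transfer, because viscous stress has the same order as curvature and inertia is quadratic. Theorem 3 replaces it.

## 2. Dissipation, amplitude and depth

By a choice of length unit, assume $\ell_j\ge1$. In both settings there is a fixed $r$ such that $\phi$ vanishes on the part of the cell $\prod[-\ell_j/2,\ell_j/2]$ outside $(-r,r)^d$. We write $(\nabla\psi)_{ik}=\partial_k\psi_i$.

We use the Korn and Nečas inequalities
$$\inf_{A\text{ constant, skew}}\|\nabla w-A\|_2\le C\|Dw\|_2,\qquad \inf_{c\in\mathbb R}\|q-c\|_2\le C\|\nabla q\|_{H^{-1}}.$$
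They hold uniformly on bounded domains of given Lipschitz character and on their dilates. If $0<h\le L$, $|\nabla h|\le L$ and $w=0$ on the bottom, then
$$\|w\|_{H^1(\Omega_h)}\le C(L)\|Dw\|_{L^2(\Omega_h)}.\tag{3}$$
To see this, extend $w$ by zero to $y>-1$, apply Korn's inequality over unit cubes in $x$, and sum. No lower bound on $h$ is needed.

Direct differentiation gives
$$\mathcal HN=\sum_{k\le d}\partial_k\big(Q_k(\nabla h)\big),\qquad Q_k=|N|e_k+\frac{\partial_kh}{|N|}N.\tag{4}$$
For Lipschitz $\psi$ vanishing on the bottom, (1) gives
$$\int_{\Omega_h}(T-\rho\,u\otimes v):\nabla\psi=\int(\sigma\mathcal H-g\eta-\kappa\phi)\,\psi(x,h)\cdot N\,dx.\tag{5}$$
Take $\psi=u$, and use $u\cdot N=\gamma e_1\cdot N=-\gamma\partial_1h$ and (4). This yields
$$2\mu\int_{\Omega_h}|Du|^2=\gamma\kappa\int\phi\,\partial_1h.\tag{6}$$
The horizontal flux $\Psi(x)=\int_0^h(u_1,\dots,u_d)\,dy$ satisfies
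$$\operatorname{div}\Psi=\gamma\,\partial_1h.\tag{7}$$

**Lemma 4.** *The only periodic wave with $\kappa=0$ is the rest state.*

*Proof.* By (6) and (3), $u=0$. So $p$ is constant and $p=g\eta-\sigma\mathcal H$. Integration gives $p=0$. Multiplying by $\eta$ and integrating gives $\eta=0$. ∎

The next lemma shows that the dissipation grows sublinearly in $\kappa$. This is what controls inertia.

**Lemma 5.** *Suppose $0<h\le L$ and $|\nabla h|\le L$. Then*
$$E\le C(L)(1+\kappa)^{\frac{d+1}{d+2}}.\tag{8}$$
*If $\zeta\in C^\infty(\mathbb T)$ and $h\ge m>0$ on $\operatorname{supp}\zeta$, then*
$$\kappa\int\zeta^2|\nabla\phi|^2\le C(L,\|\zeta\|_{C^2})\big(1+E+m^{-3/2}E^{1/2}\big).\tag{9}$$

*Proof.* We will use $\int_{\Omega_h\cap\{y<t\}}|u|^2\le t^2E$.

Fix $\zeta_0\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\varepsilon<\min(1,1/r)$. On the period cell, let $\zeta_\varepsilon$ be the product of $\zeta_0(\varepsilon x_j)$ over those $j$ with $\ell_j\ge4/\varepsilon$. An empty product is $1$. Then $\zeta_\varepsilon=1$ on $\operatorname{supp}\phi$, and its support has measure at most $C\varepsilon^{-d}$.

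Let $\chi(y)=\int_0^y\min(t/\varepsilon,1)\,dt$. Test (5) with the divergence-free field
$$\psi=\zeta_\varepsilon\chi'(y)e_1-\partial_1\zeta_\varepsilon\,\chi(y)e_n .$$
It satisfies $|\nabla\psi|\le C(\varepsilon^{-1}1_{y<\varepsilon}+\varepsilon)$ and $\psi\cdot N=-\partial_1(\zeta_\varepsilon\chi(h))$.

The left side of (5) is $O(\varepsilon^{-(d+1)/2}E^{1/2}+\varepsilon E)$. By (4) and an integration by parts, the capillary term is $O(\varepsilon^{-d-1})$. So is the gravity term. Since $|\chi(h)-h|\le\varepsilon$, the forcing term is
$$-\kappa\int\partial_1\phi\;\chi(h)=\kappa\int\phi\,\partial_1h+O(\kappa\varepsilon).$$
Together with (6) and (3), this gives
$$E\le C\big(\kappa\varepsilon+\varepsilon^{-d-1}+\varepsilon^{-(d+1)/2}E^{1/2}+\varepsilon E\big).$$
Choose $\varepsilon=\varepsilon_0(1+\kappa)^{-1/(d+2)}$ with $\varepsilon_0$ small. This proves (8).

Next, fix a smooth $\theta_0$ with $\theta_0=0$ on $(-\infty,0]$ and $\theta_0=1$ on $[1,\infty)$, and put $\theta(y)=\theta_0(y/m)$. Let $\beta(x)\in\mathbb R^d$ be supported in $\{h\ge m\}$. The field $\psi_\beta=(\theta'\beta,-\theta\operatorname{div}\beta)$ is divergence-free, and (5) becomes
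$$\int_{\Omega_h}(2\mu Du-\rho\,u\otimes v):\nabla\psi_\beta=\int\beta\cdot\nabla(\sigma\mathcal H-g\eta-\kappa\phi).\tag{10}$$
Take $\beta=\zeta^2\nabla\phi$. Then $|\nabla\psi_\beta|\le C(1+m^{-2}1_{y<m})$, so the left side is $O(1+E+m^{-3/2}E^{1/2})$. After integration by parts the terms containing $\sigma$ and $g$ are $O(1)$. This proves (9). ∎

For $d=1$, (7) says that $\Psi=\gamma(h-c)$ for a constant $c$. The following is a version of the Huh–Scriven observation [HS] that a moving contact line has infinite dissipation.

**Lemma 6.** *Let $d=1$, $|h'|\le L$ and $h_*=\min h$. Then*
$$\int\frac{(h-c)^2}{h^3}\,dx\le\frac{E}{3\gamma^2},\qquad h_*\ge\frac b3\exp\Big(-\frac{4LE}{3\gamma^2}\Big).\tag{11}$$
*If $c\ge b/2$, then also $h_*^{-2}\le C(L)(1+E)$.*

*Proof.* Since $\Psi=\int_0^h(h-y)\partial_yu_1\,dy$, the first inequality follows from Cauchy–Schwarz. As $h$ takes every value in $[h_*,b]$, it implies
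$$\int_{h_*}^b\frac{(t-c)^2}{t^3}\,dt\le\frac{LE}{3\gamma^2}.$$
For $t>0$ outside $[2c/3,2c]$ we have $|t-c|\ge t/2$. So the integral is at least $\frac14\log(b/3h_*)$, which gives the second inequality. If $c\ge b/2$ and $h_*<b/8$, integrate over $[h_*,2h_*]$ instead. ∎

**First consequences of (2).** Under (2), estimates (8) and (9) with $\zeta\equiv1$ bound $\kappa$ and $E$.

From here through Section 6, Lebesgue and Sobolev norms without a specified domain are *uniformly local*: we take the supremum of the norms over unit cubes in $x$. On a fixed torus they are equivalent to the usual norms.

Since $\nabla p=\operatorname{div}(2\mu Du-\rho u\otimes v)$, the Nečas inequality bounds $p$ in $L^2$ over each unit cube, up to a constant. Testing (5) with $\zeta(x)\theta(y)e_n$, where $\zeta$ is a bump function in that cube, bounds the constant. Hence (2) implies
$$\kappa+E+\|u\|_{H^1}+\|v\|_{6}+\|p\|_2\le C(m,L).\tag{12}$$

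## 3. In two dimensions a slope bound gives a Hölder bound

**Lemma 7.** *If $d=1$ and (2) holds, then $\|h'\|_{C^{\alpha_0}}\le C$, where $\alpha_0>0$ and $C$ depend only on $m$ and $L$.*

*Proof.* We combine the Airy stress potential with Widman's hole-filling argument. Let $\tau=(1,h')/|N|$, so that $\mathcal HN=\tau'$. Put
$$\Pi=T+\Pi_1,\qquad \Pi_1=-\rho\,u\otimes v+(g\eta+\kappa\phi)N\otimes e_2,$$
where the last term depends only on $x$. Then $\operatorname{div}\Pi=0$, and $\Pi N=\sigma\tau'$ on the surface. By (12), $\|\Pi_1\|_3\le C$.

On the simply connected layer over $\mathbb R$ there is thus an $\mathbb R^2$-valued $G$ with $\partial_xG=\Pi e_2$ and $\partial_yG=-\Pi e_1$. Since $\frac d{dx}G(x,h)=\Pi N$, we may normalize $G$ so that
$$G=\sigma\tau\quad\text{on the surface.}$$

Fix $x_0$. For $t\le t_0=\min(m,1)$ let
$$B_t=\{|x-x_0|<t,\ 0<h(x)-y<t\},\qquad e(t)=\int_{B_t}|\nabla u|^2+|\Pi|^2 .$$
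Then $e(t_0)\le C$ and $\|\Pi_1\|_{L^2(B_t)}\le Ct^{1/3}$. Let $\Sigma_t$ be the part of $\partial B_t$ below the surface, and set $l=\int_{\Sigma_t}(|\nabla v|+|\nabla G|)\,ds$. By Cauchy–Schwarz, $l^2\le Cte'(t)$.

We have $\Pi:\nabla v=\partial_xG\cdot\partial_yv-\partial_yG\cdot\partial_xv$. On the surface $v\cdot dG=0$, because $v$ is parallel to $\tau$. Stokes' theorem gives
$$\Big|\int_{B_t}\Pi:\nabla v\Big|=\Big|\int_{\Sigma_t}v\cdot dG\Big|\le l^2+\sigma|v_-\cdot(\tau_+-\tau_-)|,$$
where $\pm$ denotes values at the endpoints of $\Sigma_t$.

The last term is also quadratic in $l$. Indeed, the angle $\vartheta$ between $\tau_+$ and $\tau_-$ is at most $2\arctan L<\pi$. Since $v_\pm$ is parallel to $\tau_\pm$, we have $|v_+-v_-|\ge|v_-|\sin\vartheta$. Therefore
$$|v_-\cdot(\tau_+-\tau_-)|=|v_-|(1-\cos\vartheta)\le C|v_+-v_-|\,|\tau_+-\tau_-|\le Cl^2 .$$

Because $\Pi:\nabla v=2\mu|Du|^2+\Pi_1:\nabla u$, we obtain $\int_{B_t}|Du|^2\le Cte'(t)+Ct^{1/3}$. Averaging over radii in $[2t,4t]$ gives, for $4t\le t_0$,
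$$\int_{B_{2t}}|Du|^2\le C\big(e(4t)-e(2t)\big)+Ct^{1/3}.$$
By the Korn and Nečas inequalities there are constant matrices $A_1,A_2$ with
$$\int_{B_{2t}}|\nabla u-A_1|^2+|\Pi-A_2|^2\le C\int_{B_{2t}}|Du|^2+|\Pi_1|^2 .$$
Estimate $A_1,A_2$ on $B_{2t}\setminus B_t$, which has area $3|B_t|$. This gives
$$e(t)\le C_1\big(e(4t)-e(t)\big)+Ct^{1/3}.$$
So $e(t)\le\frac{C_1}{1+C_1}e(4t)+Ct^{1/3}$, and iteration yields $e(t)\le Ct^{2\alpha_0}$ for some $\alpha_0>0$, uniformly in $x_0$.

By Poincaré's inequality and dyadic summation, the mean of $G$ over $B_t(x_0)$ is within $Ct^{\alpha_0}$ of $\sigma\tau(x_0)$. If $|x_1-x_0|=t$, the means over $B_t(x_0)$ and $B_t(x_1)$ are both within $Ct^{\alpha_0}$ of the mean over $B_{2t}(x_0)$. Hence $\tau$ is bounded in $C^{\alpha_0}$, and so is $h'=\tau_2/\tau_1$. ∎

## 4. Flattening and a linear estimate

Let $S=\mathbb T\times(0,1)$, with top boundary $\Gamma$. For $W=(w,q,\xi)$ define
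$$\|W\|=\|w\|_{H^2}+\|q\|_{H^1}+\|\xi\|_{H^{5/2}},\qquad [W]=\|w\|_{W^{1,4}}+\|q\|_{4}+\|\xi\|_{W^{7/4,4}}.$$
Here $w,q$ are defined on $S$ and $\xi$ on $\mathbb T$. Since $n\le3$, the corresponding embeddings are compact on each cube. Thus
$$[W]\le\varepsilon\|W\|+C_\varepsilon\|W\|_2 .\tag{13}$$

Let $X$ be the space of $W$ with $\|W\|<\infty$, $w|_{z=0}=0$ and $\int\xi=0$. For $0<m<b<L$, let $\mathcal O\subset X$ be the convex open set of $U=(u,p,\eta)$ such that $h=b+\eta$ satisfies (2) with strict inequalities.

Following Beale [B], we flatten the domain with a smoothing extension of $h$. Let $\varrho\ge0$ be a mollifier supported in the unit ball, and let $\delta=\min(1,m/2L)$. Put
$$\Theta(x,z)=z\int\varrho(x')\,h\big(x+\delta(1-z)x'\big)\,dx'.$$
Then $J=\partial_z\Theta\ge m/2$, so $(x,z)\mapsto(x,\Theta)$ is a $C^1$ diffeomorphism of $S$ onto $\Omega_h$. By the standard bounds for mollifier extensions, the linear map $h\mapsto\Theta$ is bounded $C^1\to C^1$, $W^{7/4,4}\to W^{2,4}$ and $H^{5/2}\to H^3$. We keep the names $u,p,v$ for the pulled-back fields.

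Let
$$M=\begin{pmatrix}JI_d&-\nabla_x\Theta\\0&1\end{pmatrix},\qquad D^hw=\operatorname{sym}(J^{-1}\nabla w\,M^T),\qquad P(w,q)=(2\mu D^hw-qI)M .$$
Let $V=(v_1,\dots,v_d)|_\Gamma$ and $a=a(\nabla h)$. Define $\mathcal L_UW=(F_1,F_2,F_3,F_4)$ by
$$
\begin{aligned}
F_1&=-\operatorname{div}P(w,q),& F_2&=M:\nabla w&&\text{in }S,\\
F_3&=P(w,q)e_n-\sigma(a:\nabla^2\xi)N,\quad& F_{4,j}&=\partial_jw\cdot N-V\cdot\nabla\partial_j\xi&&\text{on }\Gamma,
\end{aligned}
$$
where $j\le d$. We measure $\mathcal L_UW$ in $L^2\times H^1\times H^{1/2}\times H^{1/2}$. Let $Y$ be the closed subspace in which $F_4$ is the gradient of a periodic function. Set
$$\mathcal F(\kappa,U)=\mathcal L_UU+\mathcal R(\kappa,U),\qquad \mathcal R=\big(\rho\,\nabla u\,M^Tv,\ 0,\ (g\eta+\kappa\phi)N,\ 0\big).$$
The fourth component of $\mathcal F$ is $\nabla(v\cdot N)$, so $\mathcal F$ maps $\mathbb R\times\mathcal O$ into $Y$. Incompressibility forces $v\cdot N$ to have mean zero. Hence $\mathcal F=0$ is equivalent to (1).

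The coefficients of $\mathcal L_U$ are smooth functions of $\nabla\Theta$ and $u$. Since $n\le3$, the space $W^{1,4}(S)$ is an algebra on which composition with smooth functions is smooth. Its elements multiply $H^1(S)$ and, by taking traces, $H^{1/2}(\Gamma)$. Consequently:

**(R)** *The maps $U\mapsto\mathcal L_U$ and $\mathcal R$ are smooth with respect to the weaker norm $[U]$. Each derivative is bounded on bounded sets, uniformly in the periods.*

We also use the elementary trace inequality
$$\|f\|_{L^3(\Gamma)}^3\le C\|f\|_{L^4(S)}^2\|f\|_{H^1(S)}.\tag{14}$$

**Lemma 8.** *For $U\in\mathcal O$ put*
$$\Lambda=\big\||\nabla^2h|+|V|+|\nabla V|+|(V\cdot\nabla)\nabla h|\big\|_{3},\qquad A=1+[U]+\Lambda^{3/4}.$$
*Then, whenever $\|W\|<\infty$ and $w|_{z=0}=0$,*
$$\|W\|\le C(m,L)\big(\|\mathcal L_UW\|+A[W]\big).\tag{15}$$

*Proof.* By density we may assume that $U$ and $W$ are smooth.

*Step 0: localization.* Let $\chi(x)$ be a cutoff equal to $1$ on a given unit cube and supported in its double. Consider $\mathcal L_U(\chi W)-\chi\mathcal L_UW$. Apart from the term $P\nabla\chi$, it consists of products of two $W^{1,4}$ functions with norms $O(A)$ and $O([W])$, and of their divergences and traces. Its norm is therefore $O(A[W])$.

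Take a second cutoff $\chi_1$ equal to $1$ near $\operatorname{supp}\chi$. Replace $\Theta$ by $\chi_1\Theta+(1-\chi_1)mz$, replace $h$ by the trace of this function, and replace $V$ by $\chi_1V$. This leaves $\mathcal L_U(\chi W)$ unchanged and places everything on one fixed torus. The new coefficients satisfy
$$J\ge m/2,\qquad\|\Theta\|_{C^1}\le C,\qquad\|\nabla^2\Theta\|_4\le CA,\qquad\Lambda\le CA^{4/3}.$$
It suffices to prove (15) on that torus using only these bounds.

Let $\tilde\xi$ be harmonic in $S$, equal to $\xi$ on $\Gamma$ and zero on the bottom. Put
$$Z=(w,\nabla w,q,\nabla^2\tilde\xi),\qquad R=\|\mathcal L_UW\|+A[W],\qquad \mathcal E=R^2+R\|W\|.$$
Then $\|Z\|_4\le C[W]$ and $\|Z\|_{H^1}\le C\|W\|$. By Hölder's inequality and (14),
$$
\begin{aligned}
\big\|(1+|\nabla^2\Theta|)Z\big\|_2&\le CR,\\
\int_\Gamma\big(|\nabla^2h|+|\nabla V|+|(V\cdot\nabla)\nabla h|\big)|Z|^2&\le CR^{4/3}\|W\|^{2/3}\le C\mathcal E.
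\end{aligned}\tag{16}
$$

*Step 1: tangential derivatives of $w$.* For $j\le d$, integration by parts gives
$$\int_S\partial_jP:\nabla\partial_jw=-\int_SF_1\cdot\partial_j^2w+\int_\Gamma\partial_j\big(F_3+\sigma(a:\nabla^2\xi)N\big)\cdot\partial_jw .$$
We have $M:\nabla\partial_jw=\partial_jF_2-\partial_jM:\nabla w$. So by (16) the left side equals $2\mu\int J|D^h\partial_jw|^2+O(\mathcal E)$. The terms with $F_1$ and $F_3$ are $O(\mathcal E)$.

Write $\xi_j=\partial_j\xi$. Then
$$\partial_j(a:\nabla^2\xi)=\operatorname{div}(a\nabla\xi_j)+O(|\nabla^2h||\nabla^2\xi|).\tag{17}$$
By (16), the remaining boundary term equals
$$\sigma\int_\Gamma\operatorname{div}(a\nabla\xi_j)\,\big(F_{4,j}+V\cdot\nabla\xi_j\big)+O(\mathcal E).$$
The field $a\nabla\xi_j$ is the trace of $a(\nabla_x\Theta)\nabla_x\partial_j\tilde\xi$, whose $H^1$ norm is $O(\|W\|+R)$. So the $F_{4,j}$ term is $O(\mathcal E)$.

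In the transport term the highest derivatives cancel:
$$\int_\Gamma\operatorname{div}(a\nabla\xi_j)\,V\cdot\nabla\xi_j=\int_\Gamma\Big(\tfrac12\partial_i(V_ia_{kl})\,\partial_k\xi_j\,\partial_l\xi_j-a_{kl}\,\partial_kV_i\,\partial_l\xi_j\,\partial_i\xi_j\Big),$$
with summation over $i,k,l$. This is $O(\mathcal E)$ by (16). Now (3) gives $\|\partial_jw\|_{H^1}^2\le C\mathcal E$.

*Step 2: pressure and normal derivatives.* For $\psi\in H_0^1(S)$ we have $\int\partial_jP:\nabla\psi=-\int F_1\cdot\partial_j\psi$. Hence
$$\Big|\int_S\partial_jq\;M:\nabla\psi\Big|\le C\mathcal E^{1/2}\|\psi\|_{H^1}.$$
The Nečas inequality in $\Omega_h$ bounds $\partial_jq$ up to a constant. Since $\int_S\partial_jq=0$, we get $\|\partial_jq\|_2^2\le C\mathcal E$.

Let $\tilde N=Me_n$, so $|\tilde N|\ge1$. The formulas for $\partial_zF_2$ and $F_1$ now bound
$$\tilde N\cdot\partial_z^2w\qquad\text{and}\qquad \mu J^{-1}\big(|\tilde N|^2\partial_z^2w+(\tilde N\cdot\partial_z^2w)\tilde N\big)-\partial_zq\,\tilde N$$
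in $L^2$ by $C\mathcal E^{1/2}$. Taking the scalar product of the second expression with $\tilde N$ bounds $\partial_zq$, and then $\partial_z^2w$. Thus
$$\|w\|_{H^2}^2+\|q\|_{H^1}^2+\|P\|_{H^1}^2\le C\mathcal E.$$

*Step 3: the surface.* The last component of $F_3$ gives $\|a:\nabla^2\xi\|_{H^{1/2}}^2\le C\mathcal E$. Put $\tilde\xi_j=\partial_j\tilde\xi$. By Green's formula,
$$\sum_{k,l\le d}\int_S\nabla\big(a_{kl}(\nabla_x\Theta)\partial_l\tilde\xi_j\big)\cdot\nabla\partial_k\tilde\xi_j=-\int_\Gamma\operatorname{div}(a\nabla\xi_j)\,\partial_z\tilde\xi_j .$$
The left side is at least $C^{-1}\|\nabla\nabla_x\tilde\xi_j\|_2^2-C\mathcal E$. By (16) and (17), the right side is at most $C\mathcal E^{1/2}\|W\|+C\mathcal E$.

The trace theorem and Step 2 give $\|W\|^2\le C\mathcal E+C\mathcal E^{1/2}\|W\|$. Hence $\|W\|^2\le C\mathcal E$, and so $\|W\|\le CR$. ∎

By (R), $D_U\mathcal F(\kappa,U)W-\mathcal L_UW=O([W])$. Combining this with (15) and (13),
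$$\|W\|\le C\big(\|D_U\mathcal F(\kappa,U)W\|+\|W\|_2\big),\tag{18}$$
where $C$ depends only on $m$, $L$ and bounds for $|\kappa|$ and $\|U\|$.

## 5. Proof of Theorem 3

We use the classical regularity theory for the Stokes system with no-slip or traction conditions in smooth domains [ADN]. We also use its $W^{1,4}$ version in the following form. See [G] for the no-slip condition and [MR, MW] for the traction condition.

**(CZ)** *Let $n\le3$. Let $(w,q)\in W^{1,4}\times L^4$ on a half-space be supported in a ball of radius one. Suppose*
$$\int(2\mu Dw-qI):\nabla\psi=\int \mathsf F:\nabla\psi+\mathsf f\cdot\psi .$$
*Assume that either this holds for all smooth $\psi$, or $w$ vanishes on the boundary and it holds for all smooth $\psi$ vanishing there. Then*
$$\|\nabla w\|_4+\|q\|_4\le C\big(\|\mathsf F\|_4+\|\mathsf f\|_2+\|\operatorname{div}w\|_4+\|w\|_{H^1}+\|q\|_2\big).$$

We already have (12). By Lemma 7, $\nabla h$ has a known modulus of continuity in both dimensions, and hence so does $\nabla\Theta$. Replace $(m,L)$ by $(m/2,2L)$, so that the flattened wave $U$ lies in $\mathcal O$. Put $\lambda=1+\|U\|$ and $\nu=1+[U]$.

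*Step 1: $\lambda\le C\nu^2$.* Differentiating the kinematic condition gives $V\cdot\nabla\partial_jh=\partial_ju\cdot N$. Thus (14), applied to $v$, $\nabla u$ and $\nabla^2\Theta$, gives $\Lambda^3\le C\nu^2\lambda$. Also $\|\mathcal L_UU\|=\|\mathcal R\|\le C\nu^2$. Lemma 8 yields $\lambda\le C(\nu^2+\nu^{3/2}\lambda^{1/4})$, and the claim follows.

*Step 2: $\nu\le C(1+\|\nabla^2\Theta\|_4)$.* Let $\bar Q_k=Q_k(\nabla_x\Theta)$. For $\psi$ vanishing on the bottom, (4) gives
$$\int_\Gamma\mathcal HN\cdot\psi=\sum_{k\le d}\int_S\big(\partial_k\bar Q_k\cdot\partial_z\psi-\partial_z\bar Q_k\cdot\partial_k\psi\big).$$
The other boundary term is $\int_\Gamma(g\eta+\kappa\phi)N\cdot\psi=\int_S(g\eta+\kappa\phi)N\cdot\partial_z\psi$. Therefore
$$\int_SP(u,p):\nabla\psi=\int_S\mathsf F:\nabla\psi+\mathsf f\cdot\psi,$$
where, using (12),
$$|\mathsf F|\le C(1+|\nabla^2\Theta|),\qquad\|\mathsf f\|_2\le C\|v\|_6\|\nabla u\|_3\le C\nu^{2/3}.$$

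Cut off $(u,p)$ to small balls and freeze $\nabla\Theta$ on each. A linear change of variables turns the frozen system into the Stokes system, so (CZ) applies. If the radius is small enough in terms of $m$, $L$ and the modulus of continuity, the freezing errors are absorbed on the left.

The cutoff adds $O(|u|)$ to $\mathsf F$ and to the divergence, and adds $O(|\nabla u|+|p|+|\mathsf F|)$ to $\mathsf f$. By (12),
$$\|u\|_{W^{1,4}}+\|p\|_4\le C\big(1+\|\nabla^2\Theta\|_4+\nu^{2/3}\big).$$
Since $h$ is the trace of $\Theta$, we also have $\|\eta\|_{W^{7/4,4}}\le C(1+\|\nabla^2\Theta\|_4)$. This proves the claim.

*Step 3: $\lambda\le C$.* By mollification, write $h=h_1+h_2$ with $\|h_1\|_{C^1}\le\varepsilon$ and $\|h_2\|_{C^3}\le C_\varepsilon$. Split $\Theta=\Theta_1+\Theta_2$ accordingly. Apply the Gagliardo–Nirenberg inequality $\|\nabla f\|_4^2\le C\|f\|_\infty\|f\|_{H^2}$ to $f=\nabla\Theta_1$. This gives
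$$\|\nabla^2\Theta\|_4^2\le C\varepsilon\lambda+C_\varepsilon .$$
By Steps 1 and 2, $\lambda\le C\varepsilon\lambda+C_\varepsilon$ with $C$ independent of $\varepsilon$. Choose $\varepsilon$ small.

*Step 4: higher derivatives.* Apply a horizontal derivative $\partial_x^k$ of order $k$ to $\mathcal F(\kappa,U)=0$. By (R), $D_U\mathcal F\,\partial_x^kU$ is bounded in terms of $\phi$ and the norms $\|\partial_x^jU\|$ with $j<k$. These norms also control $\|\partial_x^kU\|_2$. So (18) and induction bound every $\|\partial_x^kU\|$.

In particular $h$ is bounded in every $C^k$. Local Stokes regularity and the usual bootstrap on $v\cdot\nabla u$ now bound $u$ and $p$ in every $C^k$. ∎

## 6. Proof of Theorem 2

Fix the torus. Then $X$ and $Y$ are separable Hilbert spaces, up to equivalent norms.

**Lemma 9.** *The operator $D_U\mathcal F(0,0):X\to Y$ is invertible, and $D_U\mathcal F$ is Fredholm of index zero on $\mathbb R\times\mathcal O$. Every zero of $\mathcal F$ is smooth.*

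*Proof.* By (18), $D_U\mathcal F$ always has closed range and finite-dimensional kernel. Its index is therefore constant on the connected set $\mathbb R\times\mathcal O$. In the variable $y=bz$, and up to constant factors,
$$D_U\mathcal F(0,0)W=\Big(-\rho\gamma\partial_1w-\operatorname{div}T(w,q),\ \operatorname{div}w,\ T(w,q)e_n-(\sigma\Delta\xi-g\xi)e_n,\ \nabla(w_n+\gamma\partial_1\xi)\Big).$$
On the kernel, $w_n=-\gamma\partial_1\xi$ at the top. Hence
$$2\mu\int|Dw|^2=-\gamma\int(\sigma\Delta\xi-g\xi)\partial_1\xi=0.$$
As in Lemma 4, $W=0$.

Since the range is closed, it suffices to prove solvability for data with a single horizontal Fourier mode. For given $\xi$, the first three equations form a traction problem with skew-symmetric drift. It is uniquely solvable in $H^2\times H^1$, by the Lax–Milgram lemma and Stokes regularity, and its solution operator preserves Fourier modes.

For the zero mode the fourth equation is vacuous. For any other mode it is one scalar linear equation for the coefficient of $\xi$, which is solvable by injectivity. This proves the first two assertions.

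For smoothness we use Angenent's parameter trick. Let $\mathcal F(\kappa,U)=0$. For $t\in\mathbb R^d$, let $U^t$ be the translate of $U$, and let $\mathcal F^t$ be the map with translated $\phi$. Then $\mathcal F^t(\kappa,U^t)=0$.

Choose a projection $\pi$ onto finitely many horizontal modes that is injective on $\ker D_U\mathcal F(\kappa,U)$. The smooth map $(t,U')\mapsto(t,\mathcal F^t(\kappa,U'),\pi U')$ has injective derivative with closed range at $(0,U)$. So it has a smooth local left inverse.

Since $t\mapsto U^t$ is continuous and $t\mapsto\pi U^t$ is smooth, $t\mapsto U^t$ is smooth. Thus $h\in C^\infty$, and Stokes regularity gives $u,p\in C^\infty$. ∎

**Lemma 10.** *There are no $m,L,\omega$ for which all waves in $\mathcal C$ satisfy the hypotheses of Theorem 3.*

*Proof.* Suppose there are, and define $\mathcal O$ using $m/2$ and $2L$. Let $\mathcal Z$ be the zero set of $\mathcal F$ in $[0,\infty)\times\mathcal O$. Let $\mathcal C'$ be its component through $(0,0)$.

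By Theorem 3, a convergent sequence in $\mathcal Z$ is bounded in every $C^k$, so it converges smoothly. Hence $\mathcal C'$ corresponds to a subset of $\mathcal C$. By Theorem 3 again, $\mathcal C'$ is compact.

Fredholm maps are locally proper [Sm], so $\mathcal Z$ is locally compact. A compact component of a locally compact metric space has a compact open neighborhood. Let $\mathcal K\subset\mathcal Z$ be such a neighborhood of $\mathcal C'$.

Cover $\mathcal K$ by finitely many open balls whose closures lie in $\mathbb R\times\mathcal O$ and avoid $\mathcal Z\setminus\mathcal K$, and on whose closures $\mathcal F$ is proper. Let $\mathcal B$ be their union. Then $\mathcal F\ne0$ on $\partial\mathcal B\cap\{\kappa\ge0\}$.

By properness, Lemma 4 and the inverse function theorem, every sufficiently small $f\in Y$ has two properties:

- $\mathcal F\ne f$ on $\partial\mathcal B\cap\{\kappa\ge0\}$.
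- The equation $\mathcal F(0,U)=f$ has exactly one solution with $(0,U)\in\overline{\mathcal B}$, and $D_U\mathcal F$ is invertible there.

By the Sard–Smale theorem [Sm], we may choose such an $f$ to be a regular value of $\mathcal F$. Then $\mathcal F^{-1}(f)\cap\mathcal B\cap\{\kappa\ge0\}$ is a compact one-dimensional manifold with exactly one boundary point. This is impossible. ∎

*Proof of Theorem 2(a).* On a fixed torus, equicontinuity of $\nabla h$ bounds $\nabla h$ and $h$, since their means are fixed. So Lemma 10 gives the stated alternative, and $\mathsf S_\alpha$ is unbounded on $\mathcal C$. It is continuous and vanishes at the rest state, so it takes every value in $[0,\infty)$.

*Proof of Theorem 2(b).* Suppose $\|h'\|_\infty$ is bounded on $\mathcal C$. Then $h$ is bounded as well. If $\kappa$ is also bounded, then (8) bounds $E$, and (11) bounds $h$ away from zero. This contradicts Lemma 10.

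Now let $\phi$ be constant on no interval. It remains to show that the slope bound forces $\kappa$ to be bounded. Each wave has a point $x_0$ with $h(x_0)=b$, and $h\ge b/2$ on an interval of fixed length around it. Apply (9) with a fixed bump function translated to $x_0$.

The integral $\int\zeta(x-x_0)^2|\phi'|^2\,dx$ is positive and continuous in $x_0$, so it is bounded below. Thus $\kappa\le C(1+E)\le C(1+\kappa)^{2/3}$, which bounds $\kappa$. Hence the slope is unbounded on $\mathcal C$, and by connectedness it takes every value. ∎

## 7. Proof of Theorem 1

We work in setting (S). For $d=1$ take period $\ell$. For $d=2$ take periods $(\ell_1,\ell_2)=(\ell^2,\ell)$. In this section all norms are the usual ones, over one period or over the whole space.

### Step 1: periodic waves of size $s$

If $d=2$, Theorem 2(a) gives a wave with $\mathsf S_\alpha(h_\ell)=s$. These waves satisfy the hypotheses of Theorem 3 uniformly in $\ell$.

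Let $d=1$, and write $\mathsf S(h)=\|h-b\|_\infty+\|h'\|_\infty$. Suppose a wave has $\mathsf S(h)\le s$ and flux constant $c\ge b/2$. Then (9) with $\zeta\equiv1$ and $m=h_*$, Lemma 6 and (8) give
$$\kappa\le C(1+E)^{5/4}\le C(1+\kappa)^{5/6}.$$
So $\kappa\le K$, with $K=K(s)$ independent of $\ell$.

By Theorem 2(b) and connectedness, there is a wave with
$$\max\Big\{\frac{\mathsf S(h_\ell)}{s},\frac{\kappa_\ell}{K+1}\Big\}=1 .$$
For this wave, (8) gives $E\le C$. Then (11) gives $\ell(b-c)^2\le\int(h_\ell-c)^2\le C$. So $c\ge b/2$ for large $\ell$, whence $\kappa_\ell\le K$ and $\mathsf S(h_\ell)=s$. By (11), $h_\ell$ is also uniformly bounded away from zero.

In both dimensions, Theorem 3 now bounds $\kappa_\ell$, $\|u_\ell\|_{H^1}$ and all $C^k$ norms, uniformly in $\ell$.

### Step 2: uniform integrability

We claim that
$$\|\nabla h_\ell\|_2+\|\eta_\ell\|_6\le C.\tag{19}$$
Drop the index $\ell$. Let $\mathcal A=g-\sigma\operatorname{div}(a(\nabla h)\nabla\,\cdot\,)$, so that $\partial_j(g\eta-\sigma\mathcal H)=\mathcal A\partial_jh$. Since $g>0$ and $a(\nabla h)$ is uniformly elliptic and bounded in $C^1$, the inverse $\mathcal A^{-1}:L^2\to H^2$ is bounded uniformly in $\ell$.

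Use (10) with $\beta_j=\mathcal A^{-1}\partial_jh$. As $v$ is bounded,
$$\|\nabla h\|_2^2\le C\big(\|u\|_{H^1}+\kappa\|\nabla\phi\|_2\big)\|\beta\|_{H^2}\le C\|\nabla h\|_2 .$$

Next, $\|\Psi\|_2\le C$. If $d=1$, (7) gives $\|\eta\|_2\le C$, and (19) follows because $\eta$ is bounded.

If $d=2$, (7) gives $|\gamma||k_1||\hat\eta(k)|\le|k||\hat\Psi(k)|$ at each frequency $k$. This is the anisotropic structure identified in [LT]. It implies
$$\big\||\partial_1|^{1/2}\eta\big\|_2^2\le C\|\Psi\|_2\|\nabla\eta\|_2\le C.$$
For mean-zero functions on the unit two-torus, the anisotropic Sobolev inequality [BIN] states that
$$\|\eta\|_6\le C\big(\||\partial_1|^{1/2}\eta\|_2+\|\partial_2\eta\|_2\big).$$
It is invariant under the dilation $(x_1,x_2)\mapsto(\ell^2x_1,\ell x_2)$. So it holds on our tori with the same constant, and (19) follows.

### Step 3: limits and their energy identity

Translate the $\ell$-th wave by a point $x_\ell$ of its period cell, where either $x_\ell=0$ or $|x_\ell|\to\infty$. Along a subsequence, the translates converge locally smoothly, in the coordinates $(x,y/h)$, to a solution of (1) over $\mathbb R^d$. In the second case the forcing term is absent from the limit.

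Any such limit satisfies (2) and is bounded with all its derivatives. By Fatou's lemma,
$$u\in H^1,\qquad\nabla h\in L^2,\qquad\eta\in L^6 .$$
So $u$, $\eta$ and their derivatives tend to zero at infinity. By (1), the same holds for $p$. Thus the limit is a solitary wave, possibly trivial.

We show that it satisfies (6). Let $\zeta=\zeta_0(x_1/R^2)\zeta_0(x_2/R)$, omitting the second factor if $d=1$. Test (5) with
$$\psi=\zeta u-e_n\int_0^y\sum_{j\le d}u_j(x,y')\,\partial_j\zeta(x)\,dy'.$$
This field is divergence-free and tends to $u$ in $H^1$ as $R\to\infty$. On the surface,
$$\psi\cdot N=-\gamma\zeta\,\partial_1\eta-\Psi\cdot\nabla\zeta.$$

We have $\int v\cdot\nabla|u|^2=0$, because $|u|^2\in W^{1,1}$ and $v$ is bounded, divergence-free and tangent to the boundary. So the left side of (5) tends to $2\mu\int|Du|^2$. For large $R$ the forcing term equals $\gamma\kappa\int\phi\,\partial_1h$.

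For the capillary term, note that $(Q_k-e_k)\cdot e_1=O(|\nabla h|^2)$ and $\Psi\in H^1$. Integration by parts bounds this term by
$$CR^{-1}\big(\|\nabla h\|_2^2+\|\nabla h\|_2\|\Psi\|_{H^1}\big).$$

The gravity term equals
$$g\int\eta\,\Psi\cdot\nabla\zeta-\frac{g\gamma}2\int\eta^2\,\partial_1\zeta .$$
Here $\|\nabla\zeta\|_3+\|\partial_1\zeta\|_{3/2}\le C$, and $\nabla\zeta$ vanishes for $|x|<R$. Since $\eta\in L^6$ and $\Psi\in L^2$, this term tends to zero by Hölder's inequality. This proves (6).

In particular, **an unforced limit is trivial**. Indeed, (6) gives $u=0$. Then $\partial_1\eta=0$ by the kinematic condition, and $\eta\in L^6$ forces $\eta=0$.

### Step 4: the size is preserved

Pass to a subsequence along which the untranslated waves converge to $(\kappa,h,u,p)$. We claim that
$$\sup_{x\in\text{period cell}}\|h_\ell-h\|_{C^2(B(x,1))}\to0.\tag{20}$$
Otherwise there are points $x_\ell$, along a subsequence, at which this norm stays bounded away from zero. Local convergence forces $|x_\ell|\to\infty$. Then $h(\cdot+x_\ell)\to b$ locally smoothly, because $h$ is a solitary profile. By Step 3, $h_\ell(\cdot+x_\ell)\to b$ along a further subsequence. This is a contradiction.

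By (20), $\mathsf S(h)=s$ if $d=1$, and $\mathsf S_\alpha(h)=s$ if $d=2$. The limit is therefore nontrivial, and Step 3 shows that $\kappa>0$. ∎
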